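\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\cyl{\mathcal{Z}}

\begin{document}

\title{The Willmore conjecture for tori of the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\phi:\Sigma\rightarrow M$ be an immersion of a compact surface into a Riemannian manifold. Write $H$ for its mean curvature vector and $\bar K$ for the sectional curvature of $M$ on its tangent planes. The Willmore energy
\[
W(\phi)=\int_{\Sigma}\left(|H|^2+\bar K\right)dA
\]
does not change when the metric of $M$ is replaced by a conformal one. The oldest question about it is to find the tori of least energy.

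When $M$ is a sphere, the answer is the Clifford torus of $\S^3$, with energy $2\pi^2$, as Willmore had conjectured. Li and Yau [LY] and Montiel and Ros [MoR] proved this for a region of conformal classes. Marques and Neves [MN] proved it in $\S^3$. Very recently, Lee and Yeon [LeY] treated Lagrangian tori of $\C^2$, and Ni and Wang [NW] settled the problem in every codimension.

Montiel and Urbano [MU] began the study of the same question in the complex projective plane $\C\P^2$, with holomorphic sectional curvature $4$ and K\"ahler form $\Omega$. If $C$ is the K\"ahler function, defined by $\phi^*\Omega=C\,dA$, then
\[
W(\phi)=\int_{\Sigma}\left(|H|^2+1+3C^2\right)dA .
\]
They showed that $W$ is the mean of two conformal invariants, $W^+=\int(|H|^2+6C^2)\,dA$ and $W^-=\int(|H|^2+2)\,dA$. They conjectured that the minimal Lagrangian torus
\[
T=\{[z]\in\C\P^2\,/\,|z_1|=|z_2|=|z_3|\},
\]
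also called the Clifford torus, minimizes $W^-$ among all tori, or at least among the Lagrangian ones. As $W^+(T)=0$, either statement implies the corresponding one for $W$. Wang and Xie [WX] formulated the conjecture for both functionals and proved that $T$ is strictly stable for $W$.

The closest earlier work is that of Wang, Xie and Zhao [WXZ]. They proved the Lagrangian conjecture by applying the Chern--Lashof inequality to the Hopf bundle of the surface. They also showed that $W^-$ decreases along some non-Lagrangian deformations of $T$, so the conjecture for $W^-$ among all tori is false. This left open the exact analogue of Willmore's problem: does $T$ minimize $W$ itself among all tori? We prove that it does.

\begin{quote}
{\em Every immersion $\phi$ of a torus into $\C\P^2$ satisfies
\[
W(\phi)\geq \frac{4\pi^2}{3\sqrt3},
\]
with equality only when $\phi$ is an embedding onto a torus congruent to $T$.}
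\end{quote}

Nothing is assumed about the K\"ahler function, the complex points or the conformal class. The idea of the proof is as follows. On a minimal Lagrangian torus the Hopf bundle is flat, and its holonomy takes values in the cube roots of unity. In section 3 we attach a class $\nu\in\Z/3\Z$ to every torus with $W\leq W(T)$. It replaces the holonomy along the shortest closed geodesic of the conformally equivalent flat metric. Complex points obstruct the obvious definition of $\nu$, and we get round them by means of an auxiliary map into a larger projective space.

In section 4 we treat the two possible cases. If $\nu\neq0$, the images of the geodesics parallel to the shortest one are long on average, and this leads to the sharp bound. If $\nu=0$, the torus lifts to a periodic cylinder of $\S^5$, and its area is a multiple of a volume enclosed by that cylinder. An isoperimetric inequality for periodic surfaces, proved in section 2, shows that this case cannot occur.

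Besides classical results, the proof uses one theorem from a recent preprint, the inequality of Ni and Wang. It enters only in Lemma 2. Splitting a map into its mean and its oscillation along parallel geodesics is also an idea used in [NW]. The relation between Jacobians and isoperimetric inequalities goes back to Wente [We]; see also [Ge] and, for the level set method, [To]. Finding a good gauge for a map of small energy into a projective space is in the spirit of [MS].

\section{Isoperimetric inequalities on a flat torus}

Let $\Sigma=\R^2/\Lambda$, where $\Lambda$ is generated by $(1,0)$ and $\tau=(\tau_1,b)$, with $b>0$. Let $\cyl=\R^2/\Z(1,0)$ be the corresponding cylinder. We write $\oint$ for integration in $x\in[0,1]$ with $y$ fixed. Integrals over $\Sigma$ in which $dA$ does not appear are taken for the flat metric, and $\|\cdot\|$ is the $L^2$ norm on $\Sigma$. Our convention is $*dx=dy$, $*dy=-dx$.

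In $\C^{n+1}$ we put $(z,w)=\sum z_i\bar w_i$ and $\omega(X,Y)=\Im(Y,X)$. For a map $U$ into the unit sphere, let $[U]$ be its projection to $\C\P^n$ and let $\eta_U=\Im(dU,U)$. Then $\eta_{e^{i\beta}U}=\eta_U+d\beta$ and
\begin{equation}\label{hopf}
|d[U](X)|^2=|dU(X)|^2-\eta_U(X)^2,\qquad d\eta_U=2U^*\omega=2[U]^*\Omega .
\end{equation}
In particular $|d\eta_U|\leq|d[U]|^2$ on a surface. We start with a known inequality, the isoholonomic inequality of the Hopf bundle (see [Mg]).

\begin{lemma}
Let $U$ be a smooth map from a finite union $\Gamma$ of oriented circles into $\S^{2n+1}$. If $\theta=\int_\Gamma\eta_U$ and $L$ is the length of $[U]$, then $L^2\geq|\theta|(2\pi-|\theta|)$.
\end{lemma}
{\em Proof:\/}
Suppose first that $\Gamma=\R/\Z$. After a change of phase we have $\eta_U=\theta\,dx$. The Fourier coefficients of $U$ satisfy $\sum 2\pi k|U_k|^2=\theta$, so
\begin{equation}\label{fourier}
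\oint|[U]'|^2=\sum_k(2\pi k)^2|U_k|^2-\theta^2\geq2\pi|\theta|-\theta^2 .
\end{equation}
The infimum of the left side over all parametrizations is $L^2$. Multiplying $U$ by $e^{2\pi ikx}$ adds $2\pi k$ to $\theta$. Hence $L\geq\sqrt{\delta(2\pi-\delta)}$, where $\delta$ is the distance from $\theta$ to $2\pi\Z$. This bound is a concave increasing function of $\delta\in[0,\pi]$, so it is subadditive in $\theta$. The case of several circles follows.\hfill q.e.d.

\medskip
Let $\Psi$ be a constant three-form on $\R^N$. Its comass $|\Psi|_*$ is its largest value on an orthonormal triple. We call a smooth map $u:\cyl\rightarrow\R^N$ {\em periodic} if
\[
u(p+\tau)=Ru(p)+v
\]
for a vector $v$ and an orthogonal map $R$ which preserves $\Psi$. We put $u_0=\oint u$, $u_1=u-u_0$ and
\[
q_u(y)=\oint\left(\Psi(u_1,u_x,\partial_yu_1)+\frac32\,\Psi(u_0',u_1,u_x)\right).
\]
The function $q_u$ has period $b$, and we define
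\[
V(u)=\int_0^bq_u\,dy,\qquad \D(u)=\frac12\int_\Sigma|du|^2 .
\]
An integration by parts in $x$ gives
\begin{equation}\label{density}
\oint\Psi(u,u_x,u_y)=q_u+\frac12\frac{d}{dy}\oint\Psi(u_0,u_x,u_1).
\end{equation}
So $V(u)=\int_\Sigma\Psi(u,u_x,u_y)$ when $v=0$. In our applications $\R^N=\R^k\oplus\R^l$, the map $R$ preserves both factors, and $\Psi=\sum_i dt_i\wedge\omega_i$. Here the $t_i$ are the coordinates of $\R^k$ and the $\omega_i$ are two-forms on $\R^l$. If $u=(f,g)$ and $v=0$, a further integration by parts gives
\begin{equation}\label{split}
V(u)=3\int_\Sigma\sum_if_i\,\omega_i(g_x,g_y).
\end{equation}

We will use Almgren's theorem [A]: {\em every compactly supported integral $2$-cycle of mass $m$ in $\R^N$ bounds an integral current of mass at most $m^{3/2}/(6\sqrt\pi)$.} The next result is a version of it for periodic surfaces.

\begin{proposition}
Suppose that $b>1/3$, and let $\Theta_b=\left(1-\frac1{9b^2}\right)^{3/2}$. Then every periodic map $u$ satisfies
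\[
4\pi\,\Theta_b\,V(u)^2\leq|\Psi|_*^2\,\D(u)^3 .
\]
\end{proposition}
{\em Proof:\/}
Let $\zeta\geq0$ be a Lipschitz function on $[0,b]$ which vanishes at both ends. For $t\in\R$, define on the strip $t\leq y\leq t+b$ of $\cyl$ the map
\[
u^t=\int_t^y\zeta(y'-t)\,u_0'(y')\,dy'+\zeta(y-t)\,u_1 .
\]
It sends each boundary circle to a point, so it defines an integral cycle. Since $\Psi(u_1,u_x,u_1)=0$, we have $q_{u^t}=\zeta(y-t)^3q_u$. The contraction of $\Psi$ with the position vector has differential $3\Psi$. Hence (\ref{density}), Stokes' theorem and Almgren's theorem give
\begin{equation}\label{local}
\sqrt{4\pi}\left|\int_t^{t+b}\zeta(y-t)^3q_u\,dy\right|\leq|\Psi|_*\,{\rm Area}(u^t)^{3/2}.
\end{equation}

Consider the following functions of $y$, all of period $b$:
\[
P=\oint|u_x|^2,\quad Q=\oint|u_y|^2,\quad r^2=\oint|u_1|^2,\quad\beta=\oint\langle u_1,u_y\rangle .
\]
Wirtinger's inequality says that $4\pi^2r^2\leq P$. With $\zeta$ and $\zeta'$ evaluated at $y-t$, we have
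\[
\oint|u^t_x|^2=\zeta^2P,\qquad \oint|u^t_y|^2=Y:=\zeta^2Q+2\zeta\zeta'\beta+\zeta'^2r^2 .
\]
Put $e=\frac12(P+Q)+\epsilon$ with $\epsilon>0$. By the Schwarz and H\"older inequalities,
\[
{\rm Area}(u^t)^{3/2}\leq\left(\int_t^{t+b}\zeta\sqrt{PY}\,dy\right)^{3/2}
\leq\left(\int_0^be\right)^{1/2}\int_t^{t+b}e^{-1/2}\zeta^{3/2}(PY)^{3/4}dy .
\]

Now we integrate (\ref{local}) over $t\in[0,b]$. By periodicity, we may then let $y$ and the argument of $\zeta$ run independently over $[0,b]$. Let $I=\int_0^b\zeta^3$ and $\kappa=(4\pi^2I)^{-1}\int_0^b\zeta\zeta'^2$, and suppose that $\kappa<1$. For fixed $y$, H\"older's inequality and $\int_0^b\zeta^2\zeta'=0$ give
\[
\int_0^b\zeta^{3/2}Y^{3/4}\leq I^{1/4}\left(\int_0^b\zeta Y\right)^{3/4}\leq I\,(Q+\kappa P)^{3/4}.
\]
Also $(1-\kappa)P\,(Q+\kappa P)\leq e^2$. Therefore
\[
\sqrt{4\pi}\,|V(u)|\leq|\Psi|_*(1-\kappa)^{-3/4}\left(\int_0^be\right)^{3/2}.
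\]
Finally we take $\zeta(y)=\max\{\sin^{2/3}(\pi y/b)-\epsilon,0\}$ and let $\epsilon\rightarrow0$. Then $\kappa\rightarrow1/(9b^2)$ and $\int_0^be\rightarrow\D(u)$.\hfill q.e.d.

\medskip
We apply these two inequalities to a smooth map $U:\Sigma\rightarrow\S^{2n+1}$. Let
\[
E=\int_\Sigma|d[U]|^2,\qquad E_x=\int_\Sigma|d[U](\partial_x)|^2 .
\]
The Hodge decomposition of $\eta_U$ can be written as
\begin{equation}\label{hodge}
\eta_U=df+m_2\,dy+2\pi k\,dx+\eta,\qquad\eta=*d\varphi+\bar m\,dx,
\end{equation}
where $f,\varphi$ are functions on $\Sigma$, $k\in\Z$, and $m_2,\bar m$ are constants with $|\bar m|\leq\pi$. We put
\[
Z=\|\eta\|^2=\|d\varphi\|^2+b\,\bar m^2,\qquad m(y)=\oint\eta(\partial_x).
\]

\begin{proposition}
With the above notation:
\begin{description}
\item[i)] $\displaystyle\int_0^bm^2\leq Z$ and $\displaystyle 2\pi b|\bar m|\leq2\pi\int_0^b|m|\leq E_x+Z$.
\item[ii)] If $E<4\pi$, then $E+\|d\varphi\|^2\leq-4\pi\log(1-E/4\pi)$.
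\item[iii)] If $b>1/3$, then $\frac{32\pi}{3}\,\Theta_b\,Z\leq(E+Z)^2$.
\end{description}
\end{proposition}
{\em Proof:\/}
On $\cyl$ we consider $\hat U=e^{-i(f+m_2y+2\pi kx)}U$. It satisfies $\eta_{\hat U}=\eta$, and translation by $\tau$ multiplies it by a constant of modulus one. The mean of $m$ is $\bar m$. So i) follows from the Schwarz inequality and from Lemma 1, applied to $\hat U$ on each circle $y={\rm const}$.

To prove ii), we may suppose that $\varphi$ is not constant. For a regular value $t$ in its range, put
\[
\mu(t)=\int_{\{\varphi=t\}}|d\varphi|>0,\qquad G(t)=\int_{\{\varphi>t\}}|d[U]|^2 .
\]
Since $d\eta_U=\Delta\varphi\,dx\wedge dy$, we have $\mu=-\int_{\{\varphi>t\}}d\eta_U=\int_{\{\varphi<t\}}d\eta_U$. Hence
\[
\mu\leq\min\{G,E-G\}<2\pi .
\]
By Stokes' theorem the integral of $\eta_U$ over the boundary of $\{\varphi>t\}$ is $-\mu$. Lemma 1, the Schwarz inequality and the coarea formula then give
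\[
\mu(2\pi-\mu)\leq\left(\int_{\{\varphi=t\}}|d[U]|\right)^2\leq-\mu\,G'(t).
\]
As $G$ is monotone, we obtain
\[
\|d\varphi\|^2=\int\mu\,dt\leq\int\frac{\mu}{2\pi-\mu}\,(-G')\,dt\leq2\int_0^{E/2}\frac{w\,dw}{2\pi-w},
\]
which is ii).

To prove iii), take on $\R\oplus\C^{n+1}$ the form $\Psi=dt\wedge\omega$, whose comass is one. For $\lambda>0$ consider the periodic map $u=(\lambda(\varphi-\bar my),\hat U)$. By (\ref{hopf}) and (\ref{split}),
\[
V(\lambda\varphi,\hat U)=\frac32\lambda\int_\Sigma\varphi\,\Delta\varphi=-\frac32\lambda\|d\varphi\|^2 .
\]
The term $-\lambda\bar my$ changes only $u_0'$, and it adds $-\frac32\lambda\bar m\,m(y)$ to the function $q$. Thus
\[
V(u)=-\frac32\lambda Z,\qquad\D(u)=\frac12\left(\lambda^2Z+E+Z\right).
\]
If $Z>0$, we choose $\lambda$ so that $2\lambda^2Z=E+Z$ and apply Proposition 1.\hfill q.e.d.

\section{Tori of small energy in the complex projective plane}

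We put
\[
A_0=W(T)=\frac{4\pi^2}{3\sqrt3}=7.5976\ldots
\]
In this section $\phi:\Sigma\rightarrow\C\P^2$ is an immersion of a torus with $W(\phi)\leq A_0$. We parametrize it conformally by $\R^2/\Lambda$, with $0\leq\tau_1\leq1/2$ and $|\tau|\geq1$, so that $b\geq\sqrt3/2$. We denote its area by $A$ and put
\[
h=\int_\Sigma|H|^2dA,\qquad c=\int_\Sigma C^2dA .
\]
Thus $W=A+h+3c$. We distinguish two ranges of conformal classes, and define a number $\varepsilon$ in each of them:
\begin{description}
\item[(I)] $b\geq0.99$, and $\varepsilon=\frac12(3A_0-2\pi^2)$. Here $\varepsilon<1.527$ and $\Theta_b>0.8348$.
\item[(II)] $b<0.99$, and $\varepsilon=\frac12\Big(3A_0-\frac{4\pi^2b}{2-\sqrt{1-b^2}}\Big)$. Here $0\leq\varepsilon<0.885$ and $\Theta_b>0.7862$.
\end{description}
In range (II), $\varepsilon$ increases with $b$ and vanishes only at $b=\sqrt3/2$.

\begin{lemma}
The immersion $\phi$ is an embedding, its degree and its normal Euler number are zero, and
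\begin{equation}\label{apriori}
h+4c\leq\varepsilon,\qquad A-c\geq A_0-\varepsilon .
\end{equation}
\end{lemma}
{\em Proof:\/}
The map $[z]\mapsto zz^*-I/3$, for $|z|=1$, embeds $\C\P^2$ isometrically in a round sphere of the space $\R^8$ of trace-free Hermitian matrices, with the product $\frac12{\rm tr}(XY)$. Let $X_1,X_2$ be the horizontal lifts at $z$ of an orthonormal basis tangent to $\Sigma$. The mean curvature vector of $\Sigma$ in $\R^8$ is the orthogonal sum of $H$ and $X_1X_1^*+X_2X_2^*-2zz^*$. The second summand has squared length $3+C^2$. So the classical Willmore energy of this torus is
\[
\tilde W=3A+h+c .
\]
We use three facts about immersed tori in spheres of any dimension. If $\tilde W<8\pi$, the torus is embedded [LY]. Moreover, by [MoR] and by [NW, Theorem 1.1] respectively,
\[
\tilde W\geq\frac{4\pi^2b}{1+\tau_1^2+b^2-\tau_1},\qquad\tilde W\geq2\pi^2 .
\]
If $b<1$, then $\sqrt{1-b^2}\leq\tau_1\leq1/2$, and the denominator above is at most $2-\sqrt{1-b^2}$. Hence $\tilde W\geq3A_0-2\varepsilon$ in both ranges. Now (\ref{apriori}) follows from
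\[
2(h+4c)=3W-\tilde W,\qquad 2(A-c)=\tilde W-W .
\]

Since $\tilde W\leq3A_0<8\pi$, the map $\phi$ is an embedding. Its degree $d$ satisfies
\[
\pi|d|\leq\int_\Sigma|C|\,dA\leq\frac{W}{2\sqrt3}<\pi,
\]
so $d=0$. The normal Euler number of an embedded surface is, up to sign, its self-intersection number $d^2$.\hfill q.e.d.

\medskip
As the degree is zero, $\phi$ has a lift $\psi:\Sigma\rightarrow\S^5$. We put $a=\eta_\psi$ and $D\psi=d\psi-ia\psi$. Then $D\psi$ is the horizontal lift of $d\phi$, and $da=2C\,dA$. Let $e_1,e_2$ be the unit vectors of the induced metric in the directions of $\partial_x,\partial_y$. We define
\[
s=\det(\psi,D_{e_1}\psi,D_{e_2}\psi),\qquad Ds=ds-3ias,\qquad j=\Im(\bar s\,Ds).
\]
Then $|s|^2=1-C^2$. Replacing $\psi$ by $e^{i\beta}\psi$ multiplies $s$ by $e^{3i\beta}$, adds $d\beta$ to $a$ and does not change $j$.

The function $s$ vanishes at the complex points. We remove its zeros by adding a second component which transforms in the same way:
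\[
\Xi=\left(s,\;C\,\psi\otimes\psi\otimes\psi\right):\Sigma\longrightarrow\S^{55}\subset\C\oplus\C^{27}.
\]
The map $[\Xi]$ does not depend on the lift. For every tangent vector $X$, with length $|X|$ in the induced metric, (\ref{hopf}) gives
\begin{equation}\label{xi}
\eta_\Xi=3a+j,\qquad|d[\Xi](X)|^2+j(X)^2=|D_Xs|^2+dC(X)^2+3C^2|X|^2 .
\end{equation}
From now on $E$, $E_x$, $\eta$, $Z$ and $m$ are the objects that section 2 associates with $U=\Xi$. We also write $j_x=j(\partial_x)$.

\begin{lemma}
We have $\|Ds\|^2+\|dC\|^2=4h+12c$ and
\begin{equation}\label{budget}
E+\|j\|^2=4h+18c,\qquad E_x+\|j_x\|^2\leq\frac92h+12c .
\end{equation}
Moreover $E\leq4.204\,(h+4c)$.
\end{lemma}
{\em Proof:\/}
Let $n=(C,s)$, a unit vector of $\R\oplus\C=\R^3$, and let $\nabla n=(dC,Ds)$. Fix a point $p$ and choose the lift so that $a(p)=0$. We identify $\phi^*T\C\P^2$ with $\psi^\perp$. The three forms
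\[
\Omega,\qquad\Re\det(\psi,\cdot,\cdot),\qquad\Im\det(\psi,\cdot,\cdot)
\]
have zero covariant derivative at $p$, and $n$ is their value on $(e_1,e_2)$. Complete $e_1,e_2$ to an oriented orthonormal frame $e_1,\dots,e_4$. A rotation of $\R^3$ takes these forms at $p$ to $e^{12}+e^{34}$, $e^{13}-e^{24}$ and $e^{14}+e^{23}$.

Let $\sigma$ be the second fundamental form, and let $J^+$ be the rotation of the normal plane with $J^+e_3=e_4$. By differentiating, we find that an orientation preserving isometry from $n^\perp$ to the normal plane takes $\nabla_Xn$ to $\sigma(X,e_1)+J^+\sigma(X,e_2)$. For $X=e_1$ and $X=e_2$ this vector is $H+B$ and $J^+(H-B)$ respectively, where
\[
B=\frac12\left(\sigma(e_1,e_1)-\sigma(e_2,e_2)\right)+J^+\sigma(e_1,e_2).
\]
Hence
\[
|\nabla_{e_1}n|=|H+B|,\qquad|\nabla_{e_2}n|=|H-B|,
\]
\[
\mathcal J:=\det(n,\nabla_{e_1}n,\nabla_{e_2}n)=|H|^2-|B|^2 .
\]
The Gauss and Ricci equations give $|H|^2+6C^2=K-K^\perp+|B|^2$, where $K$ and $K^\perp$ are the Gauss and normal curvatures. This is the identity for $W^+$ in [MU, section 2], in whose notation $|\sigma^+|^2=16|B|^2$. By Lemma 2,
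\[
\int_\Sigma|B|^2dA=h+6c,\qquad\int_\Sigma\mathcal J\,dA=-6c .
\]
This proves the first assertion. Together with (\ref{xi}) and the inequality $|H+B|^2\leq3|H|^2+\frac32|B|^2$, it also proves (\ref{budget}).

From $\nabla_{e_1}n\times\nabla_{e_2}n=\mathcal J\,n$ and $da=2C\,dA$ we get
\[
dC\wedge j=-(1-C^2)\mathcal J\,dA,\qquad dj=\left(2C\mathcal J-6C(1-C^2)\right)dA .
\]
Since $\int_\Sigma d(Cj)=0$, it follows that $\int_\Sigma C^2\mathcal J\,dA=-2\int_\Sigma C^4dA$. So
\[
\int_\Sigma dC\wedge j=6c-2\int_\Sigma C^4dA\geq4c .
\]
Therefore
\[
8c\leq\frac29\|dC\|^2+\frac92\|j\|^2\leq\frac29(4h+12c)+\frac92\|j\|^2,
\]
that is, $81\|j\|^2\geq96c-16h$. Now (\ref{budget}) gives $81E\leq340h+1362c$, which implies the last assertion.\hfill q.e.d.

\begin{proposition}
There exist $\nu\in\{-1,0,1\}$ and a lift $\psi:\cyl\rightarrow\S^5$ of $\phi$ such that translation by $\tau$ multiplies $\psi$ by a constant, and
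\begin{equation}\label{gauge}
3a=2\pi\nu\,dx+\eta-j .
\end{equation}
The number $Z=\|\eta\|^2$ satisfies the following estimates.
\begin{description}
\item[i)] In range {\rm(I)}, $Z\leq2.91+4.24\,c$. Also $Z\leq0.21\,E$ if $E\leq4$, and $Z\leq1.13\,E-3.68$ if $E\geq4$.
\item[ii)] In range {\rm(II)}, $Z\leq0.215\,E<0.82$.
\end{description}
\end{proposition}
{\em Proof:\/}
In the decomposition (\ref{hodge}) of $\eta_\Xi$ we write $k=3k'+\nu$, and we multiply $\psi$ by $e^{-i(f+m_2y)/3-2\pi ik'x}$. For the new lift $\eta_\Xi=2\pi\nu\,dx+\eta$, and (\ref{xi}) gives (\ref{gauge}).

By Lemmas 2 and 3, $E\leq6.42$ in range (I) and $E\leq3.8$ in range (II). We first obtain a rough bound for $Z$. By Proposition 2 ii), $\|d\varphi\|^2\leq2.57$, and $E+\|d\varphi\|^2$ is at most $8.99$ in range (I) and at most $4.53$ in range (II). By Proposition 2 i),
\[
b\,|\bar m|\,(2\pi-|\bar m|)\leq E+\|d\varphi\|^2 .
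\]
In both ranges this gives $|\bar m|(2\pi-|\bar m|)<9.1$. As $|\bar m|\leq\pi$, we get $|\bar m|<2.3$. Hence
\[
Z\leq2.57+\frac{2.3}{2\pi-2.3}\cdot8.99<8 .
\]

In range (I), Proposition 2 iii) gives $F(Z)\leq E$, where $F(Z)=5.289\sqrt Z-Z$. The function $F$ is concave, $F(0)=0$, and
\[
F(0.84)>4,\quad F(2.91)>6.108,\quad F(3.57)>6.42,\quad F(8)>6.42 .
\]
So $Z<3.57$. On $[0,3.57]$ the function $F$ is increasing and its inverse is convex. This inverse takes the value $0$ at $0$, and its values at $4$, $6.108$, $6.42$ are at most $0.84$, $2.91$, $3.57$. Its chords over $[0,4]$ and $[4,6.42]$ give the last two estimates of i). Its chord over $[6.108,6.42]$ has an upper bound of slope less than $2.12$ starting from $2.91$. This gives the first estimate, because $E\leq4h+18c\leq6.108+2c$.

In range (II) the same argument applies to $F(Z)=5.132\sqrt Z-Z$, for which $F(0.81)>3.8$ and $F(8)>3.8$. It gives $Z\leq0.81\,E/3.8$.\hfill q.e.d.

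\section{The sharp lower bound for the functional $W$}

We can now prove the main result.

\begin{theorem}
Let $\phi:\Sigma\rightarrow\C\P^2$ be an immersion of a torus. Then
\[
W(\phi)=\int_\Sigma\left(|H|^2+1+3C^2\right)dA\geq\frac{4\pi^2}{3\sqrt3}.
\]
Equality holds exactly when $\phi$ is an embedding whose image is congruent to the Clifford torus.
\end{theorem}

By the Gauss equation, $2W$ is the integral of the squared length of the trace-free second fundamental form $\sigma^\circ$ of a torus. So the theorem has the following consequences.

\begin{corollary}
For any metric on $\C\P^2$ conformal to the Fubini--Study metric, every immersed torus satisfies
\[
\int_\Sigma|\sigma^\circ|^2dA\geq\frac{8\pi^2}{3\sqrt3},
\]
and the constant is optimal.
\end{corollary}

\begin{corollary}
A minimal torus of $\C\P^2$ satisfies
\[
{\rm Area}\,(\Sigma)+3\int_\Sigma C^2dA\geq\frac{4\pi^2}{3\sqrt3},
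\]
with equality only for the Clifford torus.
\end{corollary}

{\em Proof of Theorem 1:\/}
We suppose that $W(\phi)\leq A_0$ and prove that $\phi$ is the Clifford torus. Let $\psi$ and $\nu$ be given by Proposition 3.

\medskip
{\em The case $\nu=0$ cannot occur.}

We define two-forms $\omega_1,\dots,\omega_7$ on $\C^3$ by
\[
\sum_it_i\,\omega_i(X,Y)=t'\,\omega(X,Y)+\Re\det(t'',X,Y),\qquad t=(t',t'')\in\R\oplus\C^3=\R^7 .
\]
They come from the associative calibration of [HL]. They satisfy
\[
\sum_i\omega_i(X,Y)^2=\omega(X,Y)^2+|X|^2|Y|^2-|(X,Y)|^2\leq|X|^2|Y|^2 .
\]
Let $\Psi=\sum dt_i\wedge\omega_i$ on $\R^7\oplus\C^3$. Consider three unit vectors whose components in $\R^7$ have lengths $\sin\theta_1,\sin\theta_2,\sin\theta_3$, with $0\leq\theta_i\leq\pi/2$. Put $w=\cos(\theta_2+\theta_3)$. The value of $\Psi$ on these vectors is at most
\[
\sin\theta_1\cos\theta_2\cos\theta_3+\cos\theta_1\sin(\theta_2+\theta_3)\leq\left(\frac{(1+w)^2}4+1-w^2\right)^{1/2}\leq\frac2{\sqrt3}.
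\]
Thus $|\Psi|_*^2\leq4/3$.

Let $N=(C,\bar s\,\psi):\cyl\rightarrow\R^7$ and $u=(N,\sqrt3\,\psi)$. If translation by $\tau$ multiplies $\psi$ by $e^{i\beta}$, it multiplies $\bar s\psi$ by $e^{-2i\beta}$. This transformation preserves $\Psi$, so $u$ is periodic with $v=0$. The definitions of $C$ and $s$ give
\[
\sum_iN_i\,\omega_i(\psi_x,\psi_y)\,dx\wedge dy=(C^2+|s|^2)\,dA=dA .
\]
Hence $V(u)=9A$ by (\ref{split}), and Proposition 1 says that
\begin{equation}\label{iso}
243\,\pi\,\Theta_b\leq\frac{\D(u)^3}{A^2}.
\end{equation}

Now we estimate $\D(u)$. We have the orthogonal decompositions
\[
d\psi=D\psi+ia\psi,\qquad d(\bar s\psi)=\bar s\,D\psi+\overline{(Ds+2ias)}\,\psi .
\]
Using Lemma 3 and $|s|\leq1$, we obtain
\[
\D(u)\leq4A+2h+5c+\int_\Sigma\left(2\langle a,j\rangle+\frac72|a|^2\right).
\]
As $\nu=0$, (\ref{gauge}) says that $j=\eta-3a$. So the last integrand equals $2\langle a,\eta\rangle-\frac52|a|^2$, which is at most $\frac25|\eta|^2$. Since $h+3c\leq A_0-A$, we get
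\[
\D(u)\leq2A+2A_0-c+\frac25Z .
\]

In range (I), (\ref{apriori}) gives $0\leq c\leq A-6.07$. By Proposition 3,
\[
\D(u)\leq2A+2A_0+1.164+0.7\,c\leq2.7A+12.12 .
\]
The function $(2.7A+12.12)^3/A^2$ decreases on $[6.07,A_0]$, and it is less than $629$ at $A=6.07$. But the left side of (\ref{iso}) is greater than $637$.

In range (II) we have $A\geq6.7$ and $\D(u)\leq2A+15.53$. The function $(2A+15.53)^3/A^2$ decreases on $[6.7,A_0]$, and it is less than $540$ at $A=6.7$. But the left side of (\ref{iso}) is greater than $600$. So we have a contradiction in both ranges.

\medskip
{\em The case $\nu=\pm1$.}

Let $\theta(y)=\oint a(\partial_x)$. We apply Lemma 1 to $\psi$ on each circle $y={\rm const}$. Since $\phi$ is conformal,
\[
A=\int_0^b\oint|\phi_x|^2\,dy\geq\int_0^b\left(\pi^2-(\pi-\nu\theta)^2\right)dy .
\]
By (\ref{gauge}), $3(\pi-\nu\theta)=\pi-\nu m+\nu\oint j_x$. Proposition 2 i) gives
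\[
\int_0^b(\pi+|m|)^2dy\leq\pi^2b+E_x+2Z .
\]
Hence, for every $\lambda>0$,
\[
9A\geq9\pi^2b-\left(1+\frac1\lambda\right)\left(\pi^2b+E_x+2Z+\lambda\|j_x\|^2\right).
\]
Suppose that $2Z\leq kE-l$ for some real numbers $k\geq0$ and $l$, and that $\lambda\geq1+k$. Then
\[
E_x+2Z+\lambda\|j_x\|^2\leq(\lambda-k)\left(E_x+\|j_x\|^2\right)+k\left(E+\|j\|^2\right)-l .
\]
Using (\ref{budget}) and $W=A+h+3c$, we arrive at
\begin{equation}\label{main}
\begin{split}
9W\geq{}&\left(8-\frac1\lambda\right)\pi^2b+9h+27c\\
&-\left(1+\frac1\lambda\right)\left[\left(\frac{9\lambda-k}2\right)h+(12\lambda+6k)\,c-l\right].
\end{split}
\end{equation}

Consider range (I). If $E\leq4$, Proposition 3 allows us to take $k=0.42$, $l=0$ and $\lambda=1.42$. Then (\ref{main}) and (\ref{apriori}) give
\[
9W\geq71.28-1.54\,h-6.34\,c\geq71.28-1.59\,\varepsilon>68.8 .
\]
If $E\geq4$, we take $k=2.26$, $l=7.36$ and $\lambda=3.26$, and we get
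\[
9W\geq84.78-8.70\,h-41.84\,c\geq84.78-10.46\,\varepsilon>68.8 .
\]
Both are impossible, because $9A_0<68.4$.

Consider range (II), and suppose that $\varepsilon>0$. We take
\[
k=0.43,\qquad l=0,\qquad\lambda=\pi\sqrt{b/(4.6\,\varepsilon)} .
\]
Since $b\geq\sqrt3/2$ and $\varepsilon<0.885$, we have $\lambda>1.44$. So the bracket in (\ref{main}) is at most $4.6\,\lambda\,(h+3c)$. As $h+3c\leq\varepsilon$,
\[
9W\geq8\pi^2b-\frac{\pi^2b}\lambda-(4.6\,\lambda-4.4)\,\varepsilon=8\pi^2b-2\pi\sqrt{4.6\,b\,\varepsilon}+4.4\,\varepsilon .
\]
Write $b=\sin\alpha$, with $\alpha=\frac\pi3+2\delta<\frac\pi2$. Then $0<\sin\delta<0.19$ and $\cos\delta>0.98$. Moreover
\[
8\pi^2b-9A_0=8\pi^2\sin\delta\,(\cos\delta-\sqrt3\sin\delta),\qquad\varepsilon=\frac{6A_0\sin^2\delta}{2-\cos\alpha}.
\]
Since $\sqrt3\,b\leq2-\cos\alpha\leq2$, we have $b\,\varepsilon\leq\frac83\pi^2\sin^2\delta$ and $\varepsilon\geq3A_0\sin^2\delta$. Therefore
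\[
9(W-A_0)\geq\pi^2\sin\delta\,\left(8\cos\delta-7.005-3.7\sin\delta\right)>0,
\]
which is again impossible.

The only remaining possibility is $\varepsilon=0$ and $b=\sqrt3/2$. Then (\ref{apriori}) gives $h=c=0$ and $A\geq A_0$. So $\phi$ is minimal and Lagrangian, and $W=A=A_0$. This proves the inequality.

To identify $\phi$, note that $E=0$ and $j=0$ by Lemma 3, and that $\eta=0$ by Proposition 3. Hence $a=\frac{2\pi\nu}3dx$. As $A=\frac{8\pi^2}9b$, equality holds in (\ref{fourier}) for $\psi$ on every circle $y={\rm const}$. Thus
\[
\psi=\psi_0(y)+e^{2\pi i\nu x}\psi_1(y).
\]
It follows that $|\phi_x|^2=4\pi^2|\psi_1|^2-4\pi^2/9$ does not depend on $x$, and so it equals $8\pi^2/9$. The induced metric is therefore flat. A compact flat minimal Lagrangian surface of $\C\P^2$ covers a torus congruent to $T$ [LOY], and $\phi$ is an embedding by Lemma 2. Conversely, $T$ is minimal and Lagrangian and has area $A_0$.\hfill q.e.d.

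\begin{remark}
{\rm The theorem of Ni and Wang was used only to get $\tilde W\geq2\pi^2$ in range (I). The estimate of Montiel and Ros already gives this when $(\tau_1-\frac12)^2+(b-1)^2\leq\frac14$. For these conformal classes, and in range (II), the proof is independent of [NW].}
\end{remark}

We end with a comment on other topological types. An immersed sphere satisfies $W\geq4\pi$, by the Gauss equation. For orientable Lagrangian surfaces of genus greater than one, the inequality $W>A_0$ is contained in [WXZ]. Our argument depends on the flat structure of the torus, and it says nothing about general surfaces of higher genus. In view of the theorem of Marques and Neves, the following statement seems plausible.
\begin{quote}
{\em Up to congruence, the Clifford torus is the only minimizer of $W$ among all compact orientable surfaces immersed in $\C\P^2$.}
\end{quote}

\end{document}
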